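\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Setup}[Th]{Setup}
\newtheorem{Remark}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\New}{New}

\title{On Vector Bundles over Affinoid Toric Spaces}
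\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a complete nonarchimedean field and $P$ a commutative, cancellative, torsion free monoid. We show that all finitely generated projective modules over the completed monoid algebra $K\la P\ra$ are free if and only if $P$ is seminormal. This is the rigid analytic form of Anderson's conjecture, and it contains both L\"utkebohmert's theorem and Gubeladze's theorem over a field. We also solve Serre's problem for closed polyannuli and all other polyhedral affinoids, prove a Runge theorem for $\SL_r$, and classify vector bundles on logarithmically convex Reinhardt domains.
\end{abstract}
\maketitle

\section{Introduction}

Serre asked whether every vector bundle on affine space is trivial, and Quillen \cite{Quillen} and Suslin \cite{Suslin76} showed that it is. Anderson \cite{Anderson} conjectured the same for every normal affine toric variety. His conjecture was proved by Gubeladze \cite{Gub} in a definitive form: for a field $k$ and a commutative, cancellative, torsion free monoid $P$, all finitely generated projective $k[P]$-modules are free precisely when $P$ is \textit{seminormal}. This means that an element $m$ of the group of $P$ lies in $P$ as soon as $2m$ and $3m$ do.

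Over a complete nonarchimedean field $K$, the role of $k[P]$ is played by the Banach algebra
\[K\la P\ra=\Big\{\sum_{m\in P}a_m\chi^m\ :\ a_m\in K,\ a_m\to0\Big\}.\]
Rigid toric varieties and their perfectoid covers are glued from such algebras. Here much less has been known. The difficulty is that a vector bundle on an affinoid comes with no integral model, so one cannot simply reduce to the residue field.

After work of Gruson \cite{Gruson}, L\"utkebohmert \cite{Lutke} proved freeness for $P=\N^a\times\Z^b$, that is, for products of unit disks and unit circles (see also Kedlaya \cite{Kedlaya}). Dorfsman-Hopkins \cite{DH} treated the perfectoid polydisk. For singular cones even the case of line bundles is left as a question in \cite[Section 3.1]{DRW}. Among smooth domains, van der Put \cite{vdP} proved that line bundles on closed polyannuli are trivial, and Wang \cite{Wang} obtained freeness in higher rank after shrinking the polyannulus. Our main result is the following.

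\begin{Th}\label{main}
Let $K$ be a field which is complete for a nontrivial nonarchimedean absolute value, and let $P$ be a commutative cancellative monoid whose group is torsion free. Then every finitely generated projective $K\la P\ra$-module is free if and only if $P$ is seminormal.
\end{Th}

The proof requires us to cut affinoid toric spaces into pieces, so we work with the affinoid algebra $A_\Delta$ of an arbitrary polyhedron $\Delta$ (Definition \ref{algebraDef}). Cones give the algebras $K\la P\ra$ with $P$ normal and finitely generated, and products of intervals give closed polyannuli.

\begin{Th}\label{polyMain}
For every polyhedron $\Delta$, every finitely generated projective $A_\Delta$-module is free.
\end{Th}

We follow Cartan's method from complex analysis \cite{Cartan}, which glues local frames across a wall by approximating the transition matrix. The main new ingredient is the approximation theorem that this needs (Theorem \ref{runge}): for bounded $\Delta$, matrices of Laurent polynomials with determinant one are dense in $\SL_r(A_\Delta)$. This includes $r=2$, where even over polynomial rings elementary matrices do not generate \cite{Cohn}. To prove it we attach to a matrix and a required precision a projective module over an \textit{uncompleted} ring, which is free exactly when an approximation exists, and we then apply Quillen's induction to that module. Neither Gubeladze's theorem nor L\"utkebohmert's is used. The latter is a special case of Theorem \ref{main}, and the former follows from it over any field (Remark \ref{recover}).

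The approximation theorem also lets us pass to open domains.

\begin{Th}\label{steinMain}
Let $X$ be a logarithmically convex Reinhardt domain over $K$, as in Setup \ref{steinSetup}. Every vector bundle $\cE$ of rank $r\ge1$ on $X$ is isomorphic to $\det\cE\oplus\cO_X^{r-1}$. It is trivial if $K$ is spherically complete, or if $X$ is the whole of $(\mathbb{A}^a\times\mathbb{G}_m^b)^{\mathrm{an}}$.
\end{Th}

The case of the open disk goes back to Lazard \cite{Lazard}, whose work also shows that spherical completeness cannot be dropped. Open polydisks were studied by Gruson \cite{Gruson} and Bartenwerfer \cite{Bart}. As a consequence of Theorem \ref{steinMain}, projective modules over Robba rings in several variables are free when $K$ is spherically complete.

\section{Polyhedral Affinoid Algebras}

Throughout, $K$ is as in Theorem \ref{main}, with valuation ring $K^\circ$, maximal ideal $\fm$ and residue field $k$. We fix $\varpi\in K$ with $0<|\varpi|<1$. Rings are commutative, and projective modules are finitely generated.

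The norm of a matrix is the largest norm of an entry. If $b$ is a square matrix over a Banach algebra and $\|b-1\|\le\eps<1$, then $b$ is invertible, and both $b^{-1}$ and $\det b$ are within $\eps$ of $1$. We write $\delta(u)$ for the diagonal matrix with entries $u,1,\dots,1$.

Let $M$ be a lattice of rank $n$ with dual lattice $N$.

\begin{Def}
A \textit{polyhedron} is a nonempty set $\Delta\subseteq N_\R$ which contains no line and is defined by finitely many inequalities $\la l,x\ra\ge c$ with $l\in M$ and $c\in\R$.
\begin{enumerate}[(i)]
\item We call $\Delta$ \textit{rational} if the constants $c$ can be taken in $\Q$.
\item The \textit{recession cone} $\sigma$ of $\Delta$ is defined by the inequalities $\la l,x\ra\ge0$. Thus $\Delta$ is the sum of $\sigma$ and the convex hull of the vertices of $\Delta$. The cone $\sigma$ is \textit{smooth} if it is generated by part of a basis of $N$. This includes $\sigma=\{0\}$, the case where $\Delta$ is bounded.
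\item For $m\in M$ put $h_\Delta(m)=\inf_{x\in\Delta}\la m,x\ra$. This is finite exactly on the monoid $S_\Delta=\sigma^\vee\cap M$, and is then attained at a vertex.
\item An element $m\in M$ is \textit{interior} if it is positive on $\sigma\setminus\{0\}$.
\end{enumerate}
\end{Def}

\begin{Def}\label{algebraDef}
We let $A_\Delta$ be the Banach algebra of series $f=\sum_{m\in S_\Delta}a_m\chi^m$ with $a_m\in K$ and $|a_m||\varpi|^{h_\Delta(m)}\to0$, with the norm
\[\|f\|_\Delta=\max_m|a_m||\varpi|^{h_\Delta(m)}.\]
For a submonoid $P\subseteq S_\Delta$, we let $A_\Delta(P)$ be the closed subalgebra of series supported on $P$. When $\Delta$ is a point $x$ we write $A_x$ and $|f|_x$.
\end{Def}

If $\Delta'\subseteq\Delta$ then $A_\Delta\subseteq A_{\Delta'}$, and the inclusion does not increase norms. For $f\in A_\Delta$ the function $x\mapsto|f|_x$ is continuous on $\Delta$, being a uniform limit of the corresponding functions for finite sums. Its maximum is $\|f\|_\Delta$ and is attained at a vertex. For rational $\Delta$, the algebra $A_\Delta$ is that of an affinoid domain in $(\Spec K[S_\Delta])^{\mathrm{an}}$; see \cite[Section 6]{Rabinoff}.

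\begin{Ex}\label{examples}
If $\Delta$ is a product of bounded intervals, then $A_\Delta$ is the ring of functions on a closed polyannulus. If $P$ is a finitely generated monoid with group $M$, and $\sigma$ is the cone of those $x$ which are nonnegative on $P$, then $A_\sigma(P)=K\la P\ra$.
\end{Ex}

Given $0\ne f\in A_x$, call an exponent $m$ \textit{dominant} if $|a_m\chi^m|_x=|f|_x$. Let $\New_x(f)\subset M_\R$ be the convex hull of the finitely many dominant exponents. Gauss's lemma takes the form
\begin{equation}\label{gauss}
|fg|_x=|f|_x|g|_x,\qquad\New_x(fg)=\New_x(f)+\New_x(g).
\end{equation}
Indeed, order $M$ by any real linear form which is injective on it. Then the largest dominant exponent of $fg$ is the sum of those of $f$ and $g$. In particular all the algebras $A_\Delta(P)$ are domains, so projective modules over them have constant rank.

\begin{Lemma}\label{units}
The units of $A_\Delta$ are the elements $c\chi^m(1+w)$, where $c\in K^*$, both $m$ and $-m$ lie in $S_\Delta$, and $w$ is a series without constant term with $\|w\|_\Delta<1$.
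\end{Lemma}
\begin{proof}
Such elements are clearly units. Conversely let $u$ be a unit. By \eqref{gauss}, at each $x\in\Delta$ it has a single dominant exponent $m(x)$, and that of $u^{-1}$ is $-m(x)$. If $c\chi^m$ is the dominant term at $x$, the inequality $|u-c\chi^m|_y<|c\chi^m|_y$ persists for $y$ near $x$. So $m(x)$ is locally constant, hence constant. Then $w=u/(c\chi^m)-1$ has norm less than $1$ at every vertex.
\end{proof}

\begin{Lemma}\label{idempotents}
Let $q,q'$ be idempotent matrices over a Banach algebra. If $\|q-q'\|\max(1,\|q'\|)<1$, then $q$ and $q'$ are conjugate.
\end{Lemma}
\begin{proof}
The matrix $w=qq'+(1-q)(1-q')=1+(q-q')(2q'-1)$ is invertible, and $qw=wq'$.
\end{proof}

\begin{Def}
A submonoid $P\subseteq S_\Delta$ is \textit{adapted} to $\Delta$ if it is finitely generated, generates the group $M$, and spans the cone $\sigma^\vee$.
\end{Def}

The monoid $S_\Delta$ is adapted and seminormal. Seminormality will be used only through the following well known fact.

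\begin{Lemma}\label{interior}
A seminormal monoid $P$ adapted to $\Delta$ contains every interior element of $M$.
\end{Lemma}
\begin{proof}
By Gordan's lemma $S_\Delta$ is a finite union of translates of $P$. As $P$ generates $M$, there is $m_0\in P$ with $m_0+S_\Delta\subseteq P$. If $m$ is interior, then $jm-m_0\in S_\Delta$ for all large $j$, and so $jm\in P$. If there were a largest $j\ge1$ with $jm\notin P$, then $2jm$ and $3jm$ would lie in $P$, contradicting seminormality.
\end{proof}

\subsection{Cutting a Polyhedron}

\begin{Setup}\label{cut}
Let $l\in M$ and $c\in\R$. Let $\Delta_+$, $\Delta_-$ and $\Delta_0$ be the parts of $\Delta$ on which $\la l,x\ra\ge c$, $\la l,x\ra\le c$ and $\la l,x\ra=c$, and assume that $\Delta_0$ is nonempty. Put $A_-=A_{\Delta_-}$ and $A_0=A_{\Delta_0}$. We consider two cases.
\begin{enumerate}[(a)]
\item $A=A_\Delta$ and $A_+=A_{\Delta_+}$.
\item The element $l$ is interior, $P$ is a seminormal monoid adapted to $\Delta$, and $A=A_\Delta(P)$ and $A_+=A_{\Delta_+}(P)$.
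\end{enumerate}
The norms of $A_+$, $A_-$ and $A_0$ are written $\|\cdot\|_+$, $\|\cdot\|_-$ and $\|\cdot\|_0$.
\end{Setup}

\begin{Lemma}\label{additive}
In Setup \ref{cut} we have $A=A_+\cap A_-$ inside $A_0$. Every $f\in A_0$ is a sum $f_++f_-$ with $f_\pm\in A_\pm$ and $\|f_\pm\|_\pm\le\|f\|_0$.
\end{Lemma}
\begin{proof}
The first statement follows from $h_\Delta=\min(h_{\Delta_+},h_{\Delta_-})$. A segment joining a point of $\Delta_+$ to a point of $\Delta_-$ meets $\Delta_0$, so we also have $h_{\Delta_0}=\max(h_{\Delta_+},h_{\Delta_-})$. Let $f_-$ consist of the terms of $f$ whose exponent satisfies $h_{\Delta_-}(m)=h_{\Delta_0}(m)$, and let $f_+$ consist of the others. This settles case (a).

In case (b) we must also check that $f_+$ is supported on $P$. Let $m\notin P$. By Lemma \ref{interior} there is a nonzero $v\in\sigma$ with $\la m,v\ra\le0$, while $\la l,v\ra>0$. Moving any point of $\Delta_-$ in the direction $v$, we reach $\Delta_0$ without increasing $m$. Hence $h_{\Delta_-}(m)=h_{\Delta_0}(m)$.
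\end{proof}

\begin{Lemma}[Cartan's lemma]\label{cartan}
In Setup \ref{cut}, let $g\in\Mat_r(A_0)$ satisfy $\|g-1\|_0\le\eps<1$. Then $g=a_-a_+$ with $a_\pm\in\GL_r(A_\pm)$ and $\|a_\pm-1\|_\pm\le\eps$.
\end{Lemma}
\begin{proof}
Write $g=1+b_-+b_+$ by Lemma \ref{additive}. Then $g$ differs from $(1+b_-)(1+b_+)$ by $b_-b_+$, so $(1+b_-)^{-1}g(1+b_+)^{-1}$ is within $\eps^2$ of $1$. Repeat this step. The two resulting infinite products converge over $A_-$ and $A_+$ respectively.
\end{proof}

\begin{Cor}\label{matrixGluing}
In Setup \ref{cut}, let $g_\pm\in\SL_r(A_\pm)$ satisfy $\|g_-^{-1}g_+-1\|_0\le\eps<1$. Then there is $\tilde g\in\SL_r(A)$ with $\|\tilde g^{-1}g_\pm-1\|_\pm\le\eps$ for both signs.
\end{Cor}
\begin{proof}
Write $g_-^{-1}g_+=a_-a_+$ as in Lemma \ref{cartan}, and put $g'=g_-a_-=g_+a_+^{-1}$. This matrix and its inverse have entries in $A_+\cap A_-=A$. Its determinant is $\det a_-=\det a_+^{-1}$, which is within $\eps$ of $1$ in both norms. Take $\tilde g=g'\delta(\det g')^{-1}$.
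\end{proof}

\subsection{Weierstrass Division}

We need Weierstrass division for arbitrary real radii. Fix $x\in N_\R$ and a decomposition $M=M'\oplus\Z$. Let $t=\chi^{(0,1)}$, and let $C\subseteq A_x$ be the algebra of series supported on $M'$.

For $0\neq f\in A_x$, the projection of $\New_x(f)$ to the last coordinate is an interval. Its length is the \textit{width} of $f$, and by \eqref{gauss} widths add under multiplication. We call $f$ \textit{distinguished} if only one point of $\New_x(f)$ lies over each endpoint of the interval.

\begin{Lemma}\label{weierstrass}
Let $f\in A_x$ be distinguished of width $d$. Then
\[A_x=fA_x\oplus C\oplus Ct\oplus\dots\oplus Ct^{d-1},\]
and the ideal $fA_x$ is generated by a monic polynomial in $C[t]$ of degree $d$.
\end{Lemma}
\begin{proof}
After multiplying by a power of $t$, we may assume that the interval is $[0,d]$. Write $f=\sum f_it^i$ with $f_i\in C$, and put $f'=\sum_{i=0}^df_it^i$. Then $|f-f'|_x<\theta|f|_x$ for some $\theta<1$. Each of $f_0$ and $f_d$ has a single dominant exponent, and so is a unit of $C$.

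We can divide any $a\in C[t^{\pm1}]$ by $f'$, removing terms of degree at least $d$ by means of $f_dt^d$, and terms of negative degree by means of $f_0$. No step increases the norm. Since $C[t^{\pm1}]$ is dense, every $a\in A_x$ can therefore be written $a=qf+b+a'$, where $b\in C[t]$ has degree less than $d$, both $qf$ and $b$ have norm at most $|a|_x$, and $|a'|_x\le\theta|a|_x$. Iterating gives such an expression with $a'=0$. The sum is direct because a nonzero multiple of $f$ has width at least $d$.

Taking $a=t^d$ gives a monic polynomial $w=t^d-b=qf$ with $|b|_x\le|t^d|_x$. Its width is at most $d$, so $q$ has width $0$. The face of $\New_x(w)$ on which the last coordinate is largest is then a translate of $\New_x(q)$. But that face is a single point, because $w$ is monic and $t^d$ is dominant. So $q$ has one dominant exponent and is a unit.
\end{proof}

\begin{Cor}\label{euclid}
If $n\le1$, then $\SL_r(A_x)$ is generated by elementary matrices.
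\end{Cor}
\begin{proof}
For $n=0$ the ring is a field. For $n=1$ every nonzero element is distinguished, so $A_x$ is a Euclidean domain with respect to the width.
\end{proof}

\section{Approximation of Matrices}

This section is devoted to the following theorem of Runge type.

\begin{Th}\label{runge}
Let $\Delta$ be a polyhedron with smooth recession cone. Then $\SL_r(K[S_\Delta])$ is dense in $\SL_r(A_\Delta)$ for every $r\ge1$.
\end{Th}

Equivalently, for every $g\in\SL_r(A_\Delta)$ and $\eps>0$ there is $h\in\SL_r(K[S_\Delta])$ with $\|h^{-1}g-1\|_\Delta\le\eps$.

\subsection{Algebraic Tools}

We quote two results, neither of which needs a noetherian hypothesis. The first is the affine Horrocks theorem of Quillen and Suslin.

\begin{Prop}[{\cite[Theorem 3]{Quillen}, \cite[Chapter V]{Lam}}]\label{horrocks}
Let $B$ be a ring and $Q$ a projective $B[T]$-module. If $Q$ becomes free after inverting a monic polynomial, then $Q$ is free.
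\end{Prop}

\begin{Prop}[{\cite{BL}, \cite[Tag 0BNI]{Stacks}}]\label{patching}
Let $R\to R'$ be a ring homomorphism, and let $s\in R$ be a nonzero divisor in both rings such that $R/sR\to R'/sR'$ is an isomorphism. Then base change identifies the category of projective $R$-modules with the category of triples consisting of a projective $R[1/s]$-module, a projective $R'$-module, and an isomorphism between them over $R'[1/s]$.
\end{Prop}

Proposition \ref{horrocks} has a Laurent version, by an argument of Swan \cite{Swan}.

\begin{Lemma}\label{laurent}
Let $Q$ be a projective $B[T^{\pm1}]$-module. Suppose that $Q$ becomes free after inverting a monic polynomial $w\in B[T]$, and also after inverting a monic polynomial $w'\in B[T^{-1}]$. Then $Q$ is free.
\end{Lemma}
\begin{proof}
Put $s=T^{-1}$ and $w^*=s^{\deg w}w\in1+sB[s]$. The open sets $s\ne0$ and $w^*\ne0$ cover $\Spec B[s]$, and $Q$ is free on their intersection. So $Q$ extends to a projective $B[s]$-module. This module becomes free after inverting the monic polynomial $sw'$, and is therefore free.
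\end{proof}

The next lemma converts an approximation problem into a question about freeness. It combines Proposition \ref{patching} with the double of a ring along an ideal, a construction familiar from relative $K$-theory \cite{Milnor}.

Fix $e\ge1$, and let $\Lambda\subseteq K^\circ\times K^\circ$ be the ring of pairs which are congruent modulo $\varpi^e$. For a flat $K^\circ$-algebra $R$, write $\widehat R$ for its $\varpi$-adic completion, and put
\[D(R)=R\otimes_{K^\circ}\Lambda=\{(a,a')\in R\times R\ :\ a\equiv a'\bmod\varpi^e\}.\]
Then $D(R)[1/\varpi]=R[1/\varpi]\times R[1/\varpi]$. Given $g\in\GL_r(\widehat R[1/\varpi])$, apply Proposition \ref{patching} to $D(R)\to D(\widehat R)$ and $s=\varpi$, gluing free modules of rank $r$ by the matrix $(g,1)$. Call the resulting projective $D(R)$-module $Q(g)$. Its formation commutes with base change along maps of flat $K^\circ$-algebras, since a module is determined by its triple.

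\begin{Lemma}\label{double}
The module $Q(g)$ is free if and only if $g=hb$ for some $h\in\GL_r(R[1/\varpi])$ and $b\in1+\varpi^e\Mat_r(\widehat R)$.
\end{Lemma}
\begin{proof}
The module is free exactly when
\[(g,1)=(h_1,h_2)(b_1,b_2)\]
with $h_1,h_2\in\GL_r(R[1/\varpi])$, and with $b_1,b_2\in\GL_r(\widehat R)$ congruent modulo $\varpi^e$. Given such a factorization, we have $g=(h_1h_2^{-1})(b_2^{-1}b_1)$. Conversely, if $g=hb$ then $(g,1)=(h,1)(b,1)$.
\end{proof}

\subsection{Products of Disks, Circles and Annuli}

\begin{Def}
A \textit{box} is a polyhedron which, in some basis of $N$, is a product of points, bounded intervals and rays $[c,\infty)$. We require all these points and endpoints to be integers, except that one factor may be an arbitrary real point. A box is \textit{thin} if no factor is a bounded interval of positive length.
\end{Def}

\begin{Prop}\label{thin}
Theorem \ref{runge} holds for thin boxes.
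\end{Prop}
\begin{proof}
Rescale the coordinates by powers of $\varpi$ so that all the integral points and endpoints are $0$. The unit ball of $K[S_\Delta]$ is then
\[R=R_0[T_1,\dots,T_a,T_{a+1}^{\pm1},\dots,T_b^{\pm1}].\]
Here $R_0$ is the unit ball of $K[t^{\pm1}]$ if there is an exceptional factor with coordinate $t$, and $R_0=K^\circ$ otherwise. The ring $\widehat R$ is the unit ball of $A_\Delta$.

Let $g\in\SL_r(A_\Delta)$ and $e\ge1$. It suffices to show that $Q(g)$ is free. Indeed, Lemma \ref{double} then gives $h\in\GL_r(K[S_\Delta])$ with $\|h^{-1}g-1\|_\Delta\le|\varpi|^e$. The determinant of $h$ is within $|\varpi|^e$ of $1$, so we may replace $h$ by $h\,\delta(\det h)^{-1}$.

We apply Quillen's induction. Make a choice of $\tau_j\in\{T_j,T_j^{-1}\}$ for each $j$, with $\tau_j=T_j$ when $j\le a$. Put $V_0=K^\circ$, and let $V_j$ be the localization of $V_{j-1}[\tau_j]$ at all monic polynomials. Let $R^{(j)}$ be obtained from $R_0\otimes_{K^\circ}V_j$ by adjoining the remaining variables $T_i$, $i>j$, together with their inverses when $i>a$. Thus $R^{(0)}=R$.

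The ring $D(R^{(j-1)})$ has the form $B[T_j]$ or $B[T_j^{\pm1}]$, and $D(R^{(j)})$ is its localization at a set of polynomials monic in $\tau_j$. Suppose that $Q(g)$ becomes free over $D(R^{(j)})$ for each allowed choice of $\tau_j$. In each case it is already free after inverting a single monic polynomial. So it is free over $D(R^{(j-1)})$, by Proposition \ref{horrocks} or Lemma \ref{laurent}. By descending induction, it is enough to show that $Q(g)$ becomes free over $D(R')$ for every choice of the $\tau_j$, where $R'=R_0\otimes_{K^\circ}V$ and $V=V_b$.

We now compute $\widehat{R'}[1/\varpi]$. Let $W$ be the valuation ring of the Gauss norm on $K(T_1,\dots,T_b)$, and let $L$ be the completion of this field. Every element that we have inverted has Gauss norm $1$. So $V\subseteq W$, and $W$ is the localization of $V$ at the polynomials of Gauss norm $1$. By induction on $j$ we have $V_j/\fm V_j=k(T_1,\dots,T_j)$, because over a field every nonzero polynomial is a constant times a monic one. Hence polynomials of Gauss norm $1$ are units in $V/\fm V$. They are then units in each $V/\varpi^iV$, since $\fm V/\varpi^iV$ is a nil ideal. Therefore $V/\varpi^iV=W/\varpi^iW$, and $\widehat V=L^\circ$.

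If there is no exceptional factor, this shows that $\widehat{R'}[1/\varpi]=L$. Otherwise let $n_i$ be the least integer for which $\varpi^{n_i}t^i\in R_0$. Then
\[\bigoplus_{i\in\Z}V\varpi^{n_i}t^i\ \subseteq\ R'\ \subseteq\ \varpi^{-1}\bigoplus_{i\in\Z}V\varpi^{n_i}t^i,\]
so $\widehat{R'}[1/\varpi]$ is the algebra of Definition \ref{algebraDef} for a point of $\R$, formed over the field $L$.

In either case Corollary \ref{euclid}, applied over $L$, writes the image of $g$ as a product of elementary matrices. Approximating their entries by elements of the dense subring $R'[1/\varpi]$, we obtain the factorization of Lemma \ref{double} over $R'$. So $Q(g)$ is free over $D(R')$, as required.
\end{proof}

\begin{Prop}\label{boxes}
Theorem \ref{runge} holds for all boxes.
\end{Prop}
\begin{proof}
We induct on the number of bounded intervals of positive length, starting from Proposition \ref{thin}. Write the given box as $\Delta_-=[c,c']\times\Pi$ with $c<c'$. It is one side of a cut of $\Delta=[c,\infty)\times\Pi$, with $\Delta_0=\{c'\}\times\Pi$. The inductive hypothesis applies to both $\Delta$ and $\Delta_0$, and we have $S_\Delta\subseteq S_{\Delta_0}=S_{\Delta_-}$.

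Let $g\in\SL_r(A_-)$ and $0<\eps<1$. Choose $h\in\SL_r(K[S_{\Delta_0}])$ with $\|h^{-1}g-1\|_0\le\eps$. Corollary \ref{matrixGluing}, applied to $g_-=h^{-1}g$ and $g_+=1$, gives $\tilde g\in\SL_r(A_\Delta)$ with $\|\tilde g^{-1}h^{-1}g-1\|_-\le\eps$. Choose $h'\in\SL_r(K[S_\Delta])$ with $\|h'^{-1}\tilde g-1\|_\Delta\le\eps$. Then $\|(hh')^{-1}g-1\|_-\le\eps$.
\end{proof}

\subsection{The General Case}

\begin{proof}[Proof of Theorem \ref{runge}]
Suppose first that $\Delta$ is rational. We induct on $\dim\Delta$.

There is a box $\Pi\supseteq\Delta$ with the same affine span and the same recession cone $\sigma$. To see this, let $N'$ be the lattice of vectors of $N$ parallel to the affine span. Extend the generators of the smooth cone $\sigma$ to a basis of $N'$. The image of $\Delta$ in $(N/N')_\R$ is a rational point, and we choose a basis of $N/N'$ in which it has at most one nonzero coordinate. Lifting gives a basis of $N$ in which $\Delta$ is contained in a box as required. If $\dim\Delta=0$ then $\Delta=\Pi$, and Proposition \ref{boxes} applies.

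In general, impose the inequalities of $\Delta$ on $\Pi$ one at a time, omitting those which change nothing. By Proposition \ref{boxes}, it suffices to show that density passes from one stage $\Delta'$ to the next stage $\Delta'_+=\Delta'\cap\{\la l,x\ra\ge c\}$. Here $l$ lies in $\sigma^\vee$ and is not constant on $\Delta'$. So $\Delta'_0$ is a rational polyhedron of smaller dimension. Moreover $\Delta'_0$ and $\Delta'_-$ have the same recession cone $\sigma\cap l^\perp$, which is smooth.

Let $g\in\SL_r(A_{\Delta'_+})$ and $0<\eps<1$. By induction there is
\[h\in\SL_r(K[S_{\Delta'_0}])\subseteq\SL_r(A_{\Delta'_-})\]
with $\|h^{-1}g-1\|_0\le\eps$. Corollary \ref{matrixGluing} gives $\tilde g\in\SL_r(A_{\Delta'})$ with $\|\tilde g^{-1}g-1\|_+\le\eps$. So $\SL_r(A_{\Delta'})$ is dense in $\SL_r(A_{\Delta'_+})$, which finishes the rational case.

Now let $\Delta$ be arbitrary and $g\in\SL_r(A_\Delta)$. Choose $g'\in\Mat_r(K[S_\Delta])$ with $\|g^{-1}g'-1\|_\Delta\le\eps<1$. Slightly lowering the constants which define $\Delta$ gives a rational polyhedron $\Delta'\supseteq\Delta$ with the same recession cone. By linear programming duality, $h_\Delta(m)$ depends continuously on these constants, so we can arrange that $\|\det g'-1\|_{\Delta'}<1$. Then $g''=g'\delta(\det g')^{-1}$ lies in $\SL_r(A_{\Delta'})$ and satisfies $\|g^{-1}g''-1\|_\Delta\le\eps$. Apply the rational case to $g''$.
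\end{proof}

\section{Freeness of Projective Modules}

The following statement contains Theorem \ref{polyMain}, which is the case $P=S_\Delta$.

\begin{Th}\label{main2}
Let $\Delta$ be a polyhedron and $P$ a seminormal monoid adapted to $\Delta$. Then every projective $A_\Delta(P)$-module is free.
\end{Th}

The proof has three steps.
\begin{itemize}
\item \textbf{Local Step:} In Section \ref{localStep} we treat a single point, using Weierstrass division.
\item \textbf{Gluing Step:} In Section \ref{gluingStep} we use Theorem \ref{runge} to glue bases across a cut. This settles the case of bounded polyhedra.
\item \textbf{Boundary Step:} In Section \ref{boundaryStep} we find a basis near the toric boundary, where all the singularities lie. What remains of $\Delta$ is bounded, and one more gluing completes the proof.
\end{itemize}
We then deduce Theorem \ref{main} in Section \ref{monoids}. Throughout, $q_0$ denotes a diagonal idempotent matrix with entries $1,\dots,1,0,\dots,0$. An idempotent matrix whose image and kernel are both free is conjugate to such a $q_0$.

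\subsection{A Single Point}\label{localStep}

\begin{Prop}\label{point}
For every $x\in N_\R$, every projective $A_x$-module $E$ is free.
\end{Prop}
\begin{proof}
We may assume $n\ge1$. Since $A_x$ is a domain, $E[1/f]$ is free for some $f\ne0$. Choose a primitive vector of $N$ which takes distinct values on the dominant exponents of $f$. It gives a decomposition $M=M'\oplus\Z$ for which $f$ is distinguished. By Lemma \ref{weierstrass} we may replace $f$ by a monic polynomial $w\in C[t]$, and the map $C[t]/(w)\to A_x/(w)$ is an isomorphism.

By Proposition \ref{patching}, we can glue $E$ to a free $C[t][1/w]$-module. This gives a projective $C[t]$-module $E'$ with $E'\otimes A_x\cong E$ and with $E'[1/w]$ free. By Proposition \ref{horrocks}, $E'$ is free.
\end{proof}

\subsection{Bounded Polyhedra}\label{gluingStep}

\begin{Lemma}\label{gluing}
In Setup \ref{cut}, suppose that $\Delta_-$ is bounded. A projective $A$-module $E$ which becomes free over $A_+$ and over $A_-$ is free.
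\end{Lemma}
\begin{proof}
Let $\mathbf e_\pm$ be bases of $E\otimes A_\pm$, written as rows, so that $\mathbf e_+=\mathbf e_-g$ with $g\in\GL_r(A_0)$. By Lemma \ref{units}, applied to $\det g$, we can write
\[g=\delta(c\chi^m)\,g_1\,\delta(1+w),\qquad g_1\in\SL_r(A_0),\quad\|w\|_0<1.\]
Apply Theorem \ref{runge} to $g_1$ and the bounded polyhedron $\Delta_0$. We obtain $g=hb$ with $h\in\GL_r(K[M])$ and $\|b-1\|_0<1$. Since $\Delta_-$ is bounded, $h$ lies in $\GL_r(A_-)$.

Write $b=a_-a_+$ by Lemma \ref{cartan}. Then $\mathbf e=\mathbf e_+a_+^{-1}=\mathbf e_-ha_-$ is a basis of both $E\otimes A_+$ and $E\otimes A_-$. As $E$ is a direct summand of a free module and $A=A_+\cap A_-$, the intersection of these two modules in $E\otimes A_0$ is $E$. So $\mathbf e$ is a basis of $E$.
\end{proof}

\begin{Prop}\label{bounded}
If $\Delta$ is bounded, then every projective $A_\Delta$-module is free.
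\end{Prop}
\begin{proof}
Suppose that the image $E$ of an idempotent matrix $q$ is not free. By Lemma \ref{gluing}, whenever we cut $\Delta$, the module fails to be free on one of the two sides. Bisecting repeatedly in the coordinate directions, we find polyhedra $\Delta_1\supseteq\Delta_2\supseteq\cdots$ which shrink to a point $x$, such that $E$ is not free over any $A_{\Delta_i}$.

By Proposition \ref{point} there is an invertible matrix $u$ over $A_x$ with $u^{-1}qu=q_0$. Approximate $u$ and $u^{-1}$ by matrices $u'$ and $v'$ over $K[M]$, so that
\[|v'u'-1|_x<1,\qquad|v'qu'-q_0|_x<1.\]
By continuity, both inequalities hold for the norm of $\Delta_i$ when $i$ is large. Then $u'$ is invertible over $A_{\Delta_i}$, and $u'^{-1}qu'=(v'u')^{-1}v'qu'$ is at distance less than $1$ from $q_0$. By Lemma \ref{idempotents}, $E$ is free over $A_{\Delta_i}$, a contradiction.
\end{proof}

\subsection{The Toric Boundary}\label{boundaryStep}

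We trivialize along the boundary by means of retractions onto faces. This device comes from the algebraic theory; see \cite{Vorst} and \cite{Gub}.

\begin{proof}[Proof of Theorem \ref{main2}]
We induct on $n$. If $\sigma=\{0\}$ then $P=M$, and Proposition \ref{bounded} applies. Otherwise let $\rho_1,\dots,\rho_s$ be the rays of $\sigma$, and put $A=A_\Delta(P)$ and $P_i=P\cap\rho_i^\perp$. Deleting the terms whose exponent is not in $P_i$ defines a ring homomorphism $\pi_i\colon A\to A$. These maps are idempotent, and they commute with each other.

The monoid $P_i$ is seminormal, and its group $M_i$ has rank $n-1$. The image $\Delta_i$ of $\Delta$ in $N_\R/\R\rho_i$ is a polyhedron for the lattice $M_i$, and $P_i$ is adapted to it. Since $h_{\Delta_i}=h_\Delta$ on $P_i$, we have $\pi_i(A)=A_{\Delta_i}(P_i)$. By induction, all projective $\pi_i(A)$-modules are free.

Let $E$ be the image of an idempotent matrix $q$ over $A$, and take $q_0$ of the same size and rank. We claim that after conjugating $q$ we have $\pi_i(q)=q_0$ for all $i$. Suppose that $\pi_j(q)=q_0$ for $j<i$. Choose an invertible matrix $u$ over $\pi_i(A)$ with $u^{-1}\pi_i(q)u=q_0$. For $j<i$ we have $\pi_j\pi_i(q)=q_0$, so applying $\pi_j$ to the previous equation shows that $\pi_j(u)$ commutes with $q_0$. Hence $\pi_j(u^{-1}qu)=q_0$ for all $j\le i$, and the claim follows by induction.

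The entries of $q-q_0$ are now supported on interior elements. Fix an interior element $l$ and a large constant $c$, and cut $\Delta$ as in Setup \ref{cut}(b). If $m$ is interior, then each set $\{x\in\Delta:\la m,x\ra\le c'\}$ is bounded, and so $h_{\Delta_+}(m)\to\infty$ as $c\to\infty$. It follows that $\|q-q_0\|_+<1$ for large $c$. By Lemma \ref{idempotents}, $E$ is then free over $A_+$. The polyhedron $\Delta_-$ is bounded, so $E$ is free over $A_-$ by Proposition \ref{bounded}. Lemma \ref{gluing} shows that $E$ is free.
\end{proof}

\subsection{Completed Monoid Algebras}\label{monoids}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $P$ is seminormal. If it is finitely generated, the result follows from Theorem \ref{main2} and Example \ref{examples}.

In general, let $P_0\subseteq P$ be a finitely generated submonoid, let $\overline{P_0}$ be its normalization in its own group, and put $P'=P\cap\overline{P_0}$. This monoid is seminormal. It is finitely generated because $K[\overline{P_0}]$ is a finite module over the noetherian ring $K[P_0]$. Thus $P$ is a directed union of finitely generated seminormal monoids $P'$.

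Let $q$ be an idempotent matrix over $K\la P\ra$, and choose a matrix $y$ over some $K[P']$ which is very close to $q$. Put $z=y^2-y$. The substitution $y\mapsto3y^2-2y^3$ changes $y$ by $z(1-2y)$ and replaces $z$ by $z^2(4z-3)$. Its iterates therefore converge to an idempotent $q'$ over $K\la P'\ra$ which is still close to $q$. The image of $q'$ is free, and $q$ is conjugate to $q'$ by Lemma \ref{idempotents}.

For the converse we use Schanuel's example. Let $G$ be the group of $P$, and suppose that $m\in G\setminus P$ has $2m,3m\in P$. Put $a=\chi^m$ and $A=K\la P\ra$, and consider the $A$-submodules
\[I=(a^2,1+a),\qquad J=(a^2,1-a)\]
of $K\la G\ra$. The product $IJ$ lies in $A$ and contains $a^4+(1+a^2)(1-a^2)=1$. So $I$ is an invertible $A$-module.

Suppose that $I=uA$. Then $u$ is a unit of $K\la G\ra$ and $u^{-1}\in J$. The ring $k[G]$ is a domain whose units are monomials, so $u=c\chi^{m'}(1+w)$ with $\|w\|<1$. The element $(1+a)u^{-1}\in A$ has a nonzero coefficient at $m-m'$, and the element $(1-a)u\in A$ has a nonzero coefficient at $m'$. Both exponents then lie in $P$, and so does their sum $m$. This is a contradiction, so $I$ is not free.
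\end{proof}

\begin{Cor}\label{perfectoid}
Let $K$ be a perfectoid field of residue characteristic $p$, and let $\sigma\subseteq N_\R$ be any strongly convex rational polyhedral cone. Every projective module over the perfectoid algebra $K\la\sigma^\vee\cap M[p^{-1}]\ra$ is free.
\end{Cor}
\begin{proof}
The monoid $\sigma^\vee\cap M[p^{-1}]$ is seminormal.
\end{proof}

For line bundles and smooth cones, Corollary \ref{perfectoid} is proved in \cite[Section 3.1]{DRW}.

\begin{Remark}\label{recover}
Theorem \ref{main} implies Gubeladze's freeness theorem over any field $k$. Let $P$ be seminormal, put $B=k[P]$, and let $E$ be a projective $B$-module. For $K=k(\!(\varpi)\!)$ we have $K\la P\ra=B(\!(\varpi)\!)$, so $E$ becomes free over this ring. By Proposition \ref{patching}, $E[\varpi^{\pm1}]$ extends to a projective $B[\varpi]$-module which is free over $B[\![\varpi]\!]$. Lifting a basis modulo $\varpi$, we see that this extension is free after inverting an element of $1+\varpi B[\varpi]$. So $E[\varpi^{-1}]$ is free after inverting a monic polynomial in $\varpi^{-1}$. By Proposition \ref{horrocks} it is free over $B[\varpi^{-1}]$, and hence $E$ is free.
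\end{Remark}

\section{Vector Bundles on Reinhardt Domains}

We end by passing to increasing unions of polyhedra. Since we have proved Theorem \ref{runge} only for smooth recession cones, this section is restricted to smooth spaces.

\begin{Setup}\label{steinSetup}
Let $\sigma$ be a smooth cone and $S=\sigma^\vee\cap M$, so that $\Spec K[S]\cong\mathbb A^a\times\mathbb G_m^b$. Let $\Omega\subseteq N_\R$ be a nonempty convex open set with $\Omega+\sigma=\Omega$. Choose rational polytopes $\Pi_1,\Pi_2,\dots$ of dimension $n$ with union $\Omega$, each contained in the interior of the next. Put $\Delta_i=\Pi_i+\sigma$ and $A_i=A_{\Delta_i}$. The \textit{logarithmically convex Reinhardt domain} $X=X_\Omega$ is the union of the corresponding affinoid domains in $(\Spec K[S])^{\mathrm{an}}$. It is the whole space when $\Omega=N_\R$.
\end{Setup}

By Kiehl's theorem \cite{Kiehl}, a vector bundle on $X$ is the same as a compatible system of projective $A_i$-modules. Each of these modules is free, by Theorem \ref{polyMain}. Theorem \ref{steinMain} follows from the next two propositions.

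\begin{Prop}\label{determinant}
Two vector bundles on $X$ with the same rank and isomorphic determinants are isomorphic.
\end{Prop}
\begin{proof}
Let $(E_i)$ and $(E'_i)$ be the two systems of modules, and fix an isomorphism $\lambda$ between the determinants. As the modules are free, there are isomorphisms $\varphi_i\colon E_i\to E'_i$ with determinant $\lambda$. In a basis of $E_{i+1}$, the automorphism $\varphi_{i+1}^{-1}\varphi_i$ of $E_i$ is a matrix in $\SL_r(A_i)$. By Theorem \ref{runge} it is a limit of matrices in $\SL_r(A_{i+1})$.

Fix a basis of each $E_j$ and $E'_j$ in order to measure norms. Modifying $\varphi_2,\varphi_3,\dots$ in turn, we can arrange that $\|\varphi_{i+1}-\varphi_i\|_{\Delta_j}\le2^{-i}$ for all $j\le i$. The $\varphi_i$ then converge to a map of vector bundles on $X$. It has determinant $\lambda$, and so is an isomorphism.
\end{proof}

\begin{Prop}\label{lineBundles}
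If $\Omega=N_\R$ or $K$ is spherically complete, then every line bundle on $X$ is trivial.
\end{Prop}
\begin{proof}
Choose a generator $s_i$ over each $A_i$, and write $s_{i+1}=u_is_i$ with $u_i\in A_i^*$. By Lemma \ref{units} we can rescale the $s_i$ in turn by units of $K[S]$, so that $u_i=1+w_i$, where $w_i$ has no constant term and $\|w_i\|_{\Delta_i}<1$. It suffices to find units $v_i\in A_i^*$ with $v_i=u_iv_{i+1}$, since the generators $v_is_i$ then glue.

Fix dual Euclidean norms on $M_\R$ and $N_\R$. If $\Delta_j$ contains the $\eta$-neighborhood of a polyhedron $\Delta$, then
\begin{equation}\label{shrink}
\|\chi^m\|_\Delta\le|\varpi|^{\eta|m|}\|\chi^m\|_{\Delta_j}\qquad(m\in S).
\end{equation}
When $\Omega=N_\R$, this shows that $\|w_j\|_{\Delta_i}\to0$ as $j\to\infty$, and we take $v_i=\prod_{j\ge i}u_j$.

Now let $K$ be spherically complete. By Ingleton's theorem \cite{Ingleton}, the limit of convergent sequences extends to a linear functional of norm $1$ on all bounded sequences in $K$, which we denote by $\operatorname{Lim}$. Apply it to each coefficient of a bounded sequence in $A_{i+1}$. By \eqref{shrink} the result lies in $A_i$. This operation is bounded and commutes with multiplication by monomials, so it commutes with multiplication by any element of $A_{i+1}$.

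Put $v_{i,j}=u_iu_{i+1}\cdots u_j$ for $j\ge i$, and define
\[v_i=u_i\operatorname{Lim}_jv_{i+1,j}\in A_i.\]
Since $v_{i+1,j}=u_{i+1}v_{i+2,j}$, we have $\operatorname{Lim}_jv_{i+1,j}=v_{i+1}$ in $A_i$. Hence $v_i=u_iv_{i+1}$.

It remains to see that $v_{i+1}$ is a unit in $A_i$. Its nonconstant terms have norm at most $1$ on $\Delta_{i+1}$, so by \eqref{shrink} their sum has norm less than $1$ on $\Delta_i$. For the constant term, fix a point $x$ in the interior of $\Delta_1$. By \eqref{shrink} there is $\theta<1$ with $|w_j|_x\le\theta$ for all $j$. The constant term of each $v_{i+1,j}$ is therefore within $\theta$ of $1$, and so is that of $v_{i+1}$. Thus $\|v_{i+1}-1\|_{\Delta_i}<1$.
\end{proof}

The \textit{Robba ring in $n$ variables} is the union over $\eps>0$ of the rings $\cO(X_\Omega)$, where $\sigma=\{0\}$ and $\Omega=(0,\eps)^n$.

\begin{Cor}
If $K$ is spherically complete, for example discretely valued, then every projective module over the Robba ring in $n$ variables is free.
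\end{Cor}
\begin{proof}
The module is the image of an idempotent matrix, which is defined over $\cO(X_\Omega)$ for some $\eps$. Its image over that ring is the module of global sections of a vector bundle on $X_\Omega$, and this bundle is trivial by Theorem \ref{steinMain}.
\end{proof}

\end{document}
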